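# Uniqueness of the measure of maximal entropy for three-dimensional Reeb flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lima, Obata and Poletti proved that a transitive $C^\infty$ flow on a closed three-manifold, with positive entropy and no fixed points, has a unique measure of maximal entropy, provided it has a Birkhoff section. We remove the Birkhoff section hypothesis for all Reeb flows, with no nondegeneracy assumption. The result extends to equilibrium states, and a version of it holds on each limit set of a flow that is not transitive. The main tool is a geometric theorem: in a three-dimensional Reeb flow, the flow tube of a small transverse disc is metrically complete. We also show that the hypothesis cannot be dropped for general flows. For every $k$ there is a transitive, volume-preserving $C^\infty$ flow without fixed points that has exactly $k$ ergodic measures of maximal entropy.

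## 1. Introduction

Throughout, $M$ is a closed connected three-manifold, $X$ is a $C^\infty$ vector field without zeros, and $\varphi$ is its flow. Measures are invariant Borel probability measures. The flow is *transitive* if some point $z$ has limit set $\omega(z)=M$.

An *equilibrium state* of a continuous function $\psi$ is a measure maximizing $h_\mu(\varphi)+\int\psi\,d\mu$. For $\psi=0$ it is a *measure of maximal entropy* (MME). Following [LOP], we call $\psi$ a *positive entropy potential* if all its ergodic equilibrium states have positive entropy. An *SRB measure* is a hyperbolic measure of saddle type whose entropy equals the integral of its positive Lyapunov exponent.

A *Birkhoff section* is an immersed compact surface $\Sigma$ with the following properties. Its boundary consists of periodic orbits, and its interior is embedded in $M\setminus\partial\Sigma$ and transverse to $X$. For some $T$, it meets every orbit segment of duration $T$.

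### Known results

Buzzi, Crovisier and Sarig [BCS] proved that a transitive $C^\infty$ surface diffeomorphism with positive entropy has a unique MME. Lin and Tian [LT] recently showed that there is at most one in class $C^{1+\alpha}$.

For general $C^\infty$ three-dimensional flows with positive entropy, the best known result is that the ergodic MMEs are finite in number. This is due to Zang [Za]. Buzzi, Crovisier, Lima, Luo and Yang [BCLLY], and Li and Liu [LL], extended it to flows with fixed points.

The best uniqueness result I know is that of Lima, Obata and Poletti [LOP, Theorem 2]:

> If $\varphi$ is transitive **and has a Birkhoff section**, then every Hölder positive entropy potential has a unique equilibrium state.

Birkhoff sections exist for Riemannian geodesic flows on closed orientable surfaces [AM] and for generic Reeb flows [CM, CDHR]. To my knowledge, it is open whether every three-dimensional Reeb flow has one.

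### New results

**Theorem A.** *Let $\varphi$ be a transitive Reeb flow of a $C^\infty$ contact form on a closed three-manifold. Then every Hölder positive entropy potential has a unique equilibrium state. It is Bernoulli, and its support contains the support of every ergodic measure of positive entropy. In particular, if $h_{\rm top}(\varphi)>0$, then $\varphi$ has a unique MME. Moreover, $\varphi$ has at most one SRB measure.*

For example, this applies to every transitive Finsler geodesic flow on a closed surface. The metric need not be reversible, and the surface need not be orientable.

We replace Birkhoff sections by a weaker property. A *transverse disc* is a smoothly embedded closed disc $D\subset M$ transverse to $X$. Its *tube* is the immersion
$$\Phi:D\times\mathbb R\to M,\qquad \Phi(x,t)=\varphi^t(x).$$

**Definition.** The flow *has complete tubes* if there are a finite, possibly empty, union $E$ of periodic orbits and a Riemannian metric on $M\setminus E$ with the following property. Every point of $M\setminus E$ is interior to a transverse disc $D\subset M\setminus E$ whose tube is *complete*, meaning that closed bounded subsets of $D\times\mathbb R$ are compact for the metric pulled back by $\Phi$.

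This property is invariant under smooth time changes, since these only reparametrize the tubes.

**Theorem B.** *The flow has complete tubes in each of the following cases.*

1. *It preserves a smooth volume form and a smooth $1$-form $\lambda$ with $\lambda(X)=1$. This includes every Reeb flow, with volume form $\lambda\wedge d\lambda$.*
2. *It has a Birkhoff section.*

**Theorem C.** *Suppose $\varphi$ has complete tubes, and let $\psi$ be Hölder continuous.*

1. *For every $z\in M$, any two ergodic measures of positive entropy supported in $\omega(z)$ are homoclinically related.*
2. *Each $\omega(z)$ supports at most one ergodic equilibrium state of $\psi$ with positive entropy. The intersection of the supports of two distinct such states carries no measure of positive entropy.*
3. *If $\varphi$ is transitive, it has at most one SRB measure. If in addition $\psi$ is a positive entropy potential, then $\psi$ has a unique equilibrium state. This state is Bernoulli or Bernoulli times a rotation, and its support contains the support of every ergodic measure of positive entropy.*

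Theorems B(2) and C(3) recover the uniqueness theorem of [LOP]. Parts (1) and (2) of Theorem C need no transitivity, so they hold for every $C^\infty$ Reeb flow on a closed three-manifold.

The last result shows that some geometric hypothesis is necessary, and that preserving volume is not enough.

**Theorem D.** *For every $k\ge1$ there is a $C^\infty$ flow without fixed points on a closed three-manifold with the following properties. It preserves a smooth volume that is ergodic and has positive entropy; in particular it is transitive. It has exactly $k$ ergodic MMEs, and none of them has full support.*

### Origin of the ideas

The main new step is Theorem B(1). We show that a small transverse disc can be pushed along the flow forever, at a speed depending on the point, while it stays uniformly transverse.

Eliashberg and Hofer [EH] swept out Reeb tubes by transverse discs using holomorphic curves, for contact forms on $\mathbb R^3$ that are standard at infinity. Our construction is elementary and applies to recurrent flows. It combines an isoperimetric inequality with the usual construction of Hamilton–Jacobi subsolutions in Aubry–Mather theory (compare [CIPP]).

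The use of quadrilaterals and a Sard-type lemma in Theorem C follows [RRTU, BCS, LOP]. Lifting paths to tubes replaces the global surface used there. Theorem D uses Wilson's mirror construction of plugs [Wi].

## 2. Complete tubes: proof of Theorem B

### 2.1. Flat discs

Assume the hypothesis of B(1), and put $\Omega=i_X\mathrm{vol}$. Cartan's formula gives $i_Xd\lambda=0$, so $d\lambda=f\Omega$ for a smooth function $f$. Rescale the volume form so that $|f|\le1$.

On $\xi=\ker\lambda$, choose an inner product whose area element is $|\Omega|$. For $v\in TM$, let $|v|_\xi$ be the norm of $v-\lambda(v)X$. Give $M$ the Riemannian metric $|v|^2=\lambda(v)^2+|v|_\xi^2$. Fix $L\geq1$ such that
$$|d\varphi^t v|_\xi\le L|v|_\xi\qquad\text{for } |t|\le2 .$$

Let $\mathbb D$ be the closed unit disc, and let $u:\mathbb D\to M$ be a smooth immersion transverse to $X$. Then $\|v\|_u=|du(v)|_\xi$ is a Riemannian metric on $\mathbb D$, with area element $|u^*\Omega|$. We call $u$ *flat* if
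$$|u^*\lambda(v)|\le\|v\|_u\qquad\text{for all }v\in T\mathbb D.$$
In that case $|du(v)|\le\sqrt2\,\|v\|_u$.

For smooth $g:\mathbb D\to\mathbb R$, put $u_g(x)=\varphi^{g(x)}(u(x))$. Then $du_g(v)=d\varphi^{g}(du(v))+dg(v)X$. So $u_g$ is again a transverse immersion, and
$$u_g^*\lambda=u^*\lambda+dg,\qquad u_g^*\Omega=u^*\Omega,\qquad \|\cdot\|_{u_g}\le L\|\cdot\|_{u_h}\ \text{ if }|g-h|\le2. \tag{1}$$

The next lemma says that flat discs of small area are thin, however long they are. Polygons in $\mathbb D$ are understood in the Euclidean sense.

**Lemma 2.1.** *For every $\varepsilon>0$ there is $a(\varepsilon)>0$ such that every flat $u$ of area at most $a(\varepsilon)$ has the following properties in the metric $\|\cdot\|_u$.*

(i) *Every point of $\mathbb D$ is within distance $\varepsilon$ of $\partial\mathbb D$.*

(ii) *If a simple closed polygon $c\subset\mathbb D$ bounds the region $V$, then $\operatorname{area}(V)\le\varepsilon\operatorname{length}(c)$.*

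*Proof.* By compactness, there are constants $\rho>0$ and $K\ge1$ and an open cover $B_1',\dots,B_J'$ of $M$ with the following property. The closed $\rho$-neighbourhood of $B_i'$ lies in an open flow box $B_i$, whose projection $p_i:B_i\to\mathbb R^2$ along the flow satisfies
$$K^{-1}|v|_\xi\le|dp_i(v)|\le K|v|_\xi .$$
Choose $r>0$ with $4Kr<\rho$ and $4JK^3r\le\varepsilon$. Set $a(\varepsilon)=r^2/(2K^2)$.

Fix $i$, and put
$$U=u^{-1}(B_i)\cap\operatorname{int}\mathbb D,\qquad U'=u^{-1}(B'_i)\cap\operatorname{int}\mathbb D.$$
The map $P=p_i\circ u:U\to\mathbb R^2$ is a local diffeomorphism. Use it to pull back Lebesgue measure to a measure $m$, and the coordinate vector fields to vector fields $e_1,e_2$. We have $K^{-2}\operatorname{area}\le m\le K^2\operatorname{area}$. The local flows $\phi_1,\phi_2$ of $e_1,e_2$ preserve $m$.

For $q\in U'$ and $(s,t)\in(0,r)^2$, the *hook* $(q,s,t)$ is the path that starts at $q$, follows $e_1$ for time $s$, and then follows $e_2$ for time $t$. As long as it is defined, its length is at most $2Kr$. By flatness, its image in $M$ has length less than $\rho$, and so stays in a compact subset of $B_i$. Hence a hook can fail to be defined only by running into $\partial\mathbb D$.

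Fix $q$, and let $G_q$ be the open set of those $(s,t)$ whose hook is defined. The endpoint map $G_q\to U$, followed by $P$, is the translation $(s,t)\mapsto P(q)+(s,t)$. So the endpoint map is injective and carries Lebesgue measure to $m$. Therefore
$$\operatorname{Leb}(G_q)\le m(U)\le K^2a(\varepsilon)=r^2/2.$$
Thus *at least half of the hooks at $q$ run into $\partial\mathbb D$*. Since $2Kr\le\varepsilon$, this proves (i).

For (ii), we may assume $c\subset\operatorname{int}\mathbb D$, by applying homotheties and passing to the limit. For $j=1,2$, let $Z_j$ be the set of points $\phi_j^{-\tau}(y)$ with $y\in c\cap U$ and $0\le\tau\le r$, whenever these are defined. The area formula gives
$$m(Z_j)\le Kr\operatorname{length}(c).$$

Fix $(s,t)$. If $q\in V\cap U'$ and the hook $(q,s,t)$ runs into $\partial\mathbb D$, then it first meets $c$. So either $q\in Z_1$, or $\phi_1^s(q)$ is defined and lies in $Z_2$. The set of such $q$ has $m$-measure at most $2Kr\operatorname{length}(c)$. Averaging over $(s,t)$ and using Fubini's theorem, we get
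$$\tfrac12\,m(V\cap U')\le2Kr\operatorname{length}(c).$$
Hence $\operatorname{area}(V\cap U')\le4K^3r\operatorname{length}(c)$. Summing over $i$ proves (ii). ∎

### 2.2. Correcting a disc

For a smooth $1$-form $\alpha$ on $\mathbb D$, put
$$b(\alpha)=\int_{\mathbb D}|d\alpha|+\int_{\partial\mathbb D}|\alpha|,$$
where the second term uses the restriction of $\alpha$ to $T\partial\mathbb D$. This number does not involve a metric.

**Lemma 2.2.** *Let $\|\cdot\|$ be any Riemannian metric on $\mathbb D$, and let $\varepsilon>0$. Suppose that $b(\alpha)<1/8$ and that $|\int_c\alpha|\le\varepsilon\operatorname{length}(c)$ for every simple closed polygon $c$. Then there is a smooth $h:\mathbb D\to\mathbb R$ such that*
$$\|\alpha+dh\|\le2\varepsilon\ \text{ on }\mathbb D,\qquad |h|\le1/8\ \text{ on }\partial\mathbb D.$$

*Proof.* For a polygonal path $c$, put $I(c)=\varepsilon\operatorname{length}(c)-\int_c\alpha$. Let $h_0(x)$ be the infimum of $I(c)$ over polygonal paths from a point of $\partial\mathbb D$ to $x$.

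After subdivision, such a path is a walk in a finite plane graph. Erasing a simple closed polygon from the walk does not increase $I$. Neither does erasing an edge traversed back and forth. So the infimum may be taken over simple or constant paths.

Let $x\in\partial\mathbb D$. The constant path gives $h_0(x)\le0$. Now let $c$ be a simple path joining two distinct boundary points. The path $(1-\delta)c$, together with two radial segments and an arc of $\partial\mathbb D$, forms a Jordan curve. Applying Stokes' theorem and letting $\delta\to0$ gives $|\int_c\alpha|\le b(\alpha)$. Therefore
$$-b(\alpha)\le h_0\le0\quad\text{on }\partial\mathbb D .$$

For all $x,y\in\mathbb D$ we have $h_0(y)\le h_0(x)+I([x,y])$. It follows that $h_0$ is finite and Lipschitz, and that $\|\alpha+dh_0\|\le\varepsilon$ almost everywhere.

Let $\beta$ be a smooth probability density with compact support in $\operatorname{int}\mathbb D$, and set
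$$h(x)=\int h_0\big((1-\delta)x+\delta y\big)\beta(y)\,dy .$$
This function is smooth on $\mathbb D$ and converges uniformly to $h_0$ as $\delta\to0$. The covector $dh_x$ is $1-\delta$ times an average of values of $dh_0$ near $x$. The sets $\{\zeta:\|\alpha_x+\zeta\|_x\le\varepsilon\}$ are compact and convex, and they depend continuously on $x$. So $h$ has the required properties when $\delta$ is small. ∎

**Proposition 2.3.** *Let $\varepsilon=1/(8L)$. Let $u$ be flat, with area at most $a(\varepsilon)$ and $b(u^*\lambda)<1/8$. Then there are smooth functions $g_n:\mathbb D\to\mathbb R$, $n\in\mathbb Z$, with $g_0=0$, such that*
$$u_{g_n}\text{ is flat},\qquad |g_n-n|\le\tfrac18\ \text{ on }\partial\mathbb D,\qquad \tfrac12\le g_{n+1}-g_n\le\tfrac32\ \text{ on }\mathbb D.$$

*Proof.* Put $\alpha=u^*\lambda$. Suppose $g_n$ has been constructed for some $n\geq0$, and write $\|\cdot\|_n=\|\cdot\|_{u_{g_n}}$.

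By (1), $u_{g_n}$ has the same area element as $u$, so Lemma 2.1 applies to it. If a simple closed polygon $c$ bounds $V$, then
$$\Big|\int_c\alpha\Big|=\Big|\int_Vu^*d\lambda\Big|\le\operatorname{area}(V)\le\varepsilon\operatorname{length}_n(c).$$
Apply Lemma 2.2 to the *original* form $\alpha$ and the *current* metric $\|\cdot\|_n$. Using the original form keeps the boundary errors from accumulating. With the resulting $h$, put $g_{n+1}=n+1+h$.

Let $w=g_{n+1}-g_n-1$. On $\partial\mathbb D$ we have $|w|\le1/4$. Since $u_{g_n}$ is flat,
$$\|dw\|_n\le\|\alpha+dg_{n+1}\|_n+\|\alpha+dg_n\|_n\le2\varepsilon+1\le2.$$
Lemma 2.1(i) now gives $|w|\le\frac14+2\varepsilon\le\frac12$ on all of $\mathbb D$. This is the bound on $g_{n+1}-g_n$.

We may therefore use the last part of (1), which gives
$$|u_{g_{n+1}}^*\lambda(v)|\le2\varepsilon\|v\|_n\le2\varepsilon L\|v\|_{n+1}\le\|v\|_{n+1}.$$
So $u_{g_{n+1}}$ is flat. For negative indices, repeat the argument with $g_{n-1}=n-1+h$. ∎

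### 2.3. Proof of Theorem B

**(1)** Take $E=\emptyset$ and the metric of §2.1. For any $p\in M$, a sufficiently small round disc tangent to $\xi_p$ at its centre $p$ satisfies the hypotheses of Proposition 2.3. Parametrize it by $u$, and put $\alpha=u^*\lambda$. The compact slabs
$$S_n=\{(x,t):g_n(x)\le t\le g_{n+1}(x)\}$$
cover $\mathbb D\times\mathbb R$.

Let $W=(v,\tau)$ be a tangent vector at a point of $S_n$. Then $\lambda(d\Phi(W))=\tau+\alpha(v)$ and $\|v\|_n\le L|d\Phi(W)|_\xi$. By flatness,
$$|\tau-dg_n(v)|\le|\tau+\alpha(v)|+|(\alpha+dg_n)(v)|\le(1+L)\,|d\Phi(W)|.$$
The function $t-g_n(x)$ vanishes on the bottom of $S_n$ and is at least $1/2$ on its top. So every path crossing $S_n$ has length at least $1/(2+2L)$. A bounded set therefore meets only finitely many slabs, and the tube is complete.

**(2)** Take $E=\partial\Sigma$. The first return time $\tau:\operatorname{int}\Sigma\to(0,T]$ is smooth [LOP, Lemma 2.2]. Each orbit in $M\setminus E$ meets $\Sigma$ at a closed discrete set of times.

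Choose a smooth nondecreasing $\beta:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. The formula
$$\theta(\varphi^tx)=\beta(t/\tau(x)),\qquad x\in\operatorname{int}\Sigma,\quad 0\le t\le\tau(x),$$
defines a smooth map $\theta:M\setminus E\to\mathbb R/\mathbb Z$. Add $d\theta^2$ to any Riemannian metric on $M\setminus E$.

For any transverse disc $D\subset M\setminus E$, the map $\theta\circ\Phi$ lifts to a $1$-Lipschitz real function on $D\times\mathbb R$. This function is nondecreasing in $t$ and increases by at least $1$ in time $2T$. It is therefore proper, and the tube is complete. ∎

## 3. Results used from hyperbolic dynamics

By Ruelle's inequality, an ergodic measure $\mu$ of positive entropy is hyperbolic of saddle type. Almost every point $x$ has weak stable and unstable manifolds $W^s(x)$ and $W^u(x)$, which are flow-invariant immersed $C^\infty$ surfaces. Arcs and discs in them are always taken in their intrinsic topology.

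Two ergodic hyperbolic measures are *homoclinically related*, written $\mu\sim\nu$, if the following holds for $\mu$-a.e. $x$ and $\nu$-a.e. $y$: the manifolds $W^u(x)$ and $W^s(y)$ have a point of transverse intersection, and so do $W^s(x)$ and $W^u(y)$. This is an equivalence relation [BCL, Proposition 10.1]. We identify a periodic orbit with the measure it carries.

None of the following results assumes a Birkhoff section. In (H1)–(H3), $\mu$ is ergodic with positive entropy.

**(H1) Pesin blocks.** There are compact sets of measure arbitrarily close to $1$ on which the local stable and unstable manifolds have uniform size and vary continuously in the $C^1$ topology.

**(H2) Periodic orbits.** The measure $\mu$ is homoclinically related to infinitely many hyperbolic periodic orbits. Each of these then has a transverse homoclinic orbit. This is the flow version of Katok's theorem [Ka]; see [LOP, proof of Proposition 3.1] or [BCLLY, Theorem 1.5].

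**(H3) Inclination lemma** [BCL, proof of Proposition 10.1]. If $O\sim\mu$ is periodic, then for $\mu$-a.e. $x$ every compact disc in $W^u(x)$ is a $C^1$ limit of discs in $W^u(O)$. The same holds for stable manifolds.

**(H4) Horseshoes** [PT, Chapter 2 and Appendix 1]. Let $O$ be a hyperbolic periodic orbit with a transverse homoclinic orbit. A local transversal at $o\in O$ contains a two-branch horseshoe, for flow holonomy maps, with $o$ as a fixed point. Its local stable manifolds are disjoint arcs $W_{\mathbf i}$, $\mathbf i\in\{0,1\}^{\mathbb N}$, with $o$ interior to $W_{000\ldots}$. They have these properties:

- They depend continuously on $\mathbf i$ in the $C^\infty$ topology, and they lie in $W^s(O)$ when $\mathbf i$ is eventually $0$.
- Their tangent line field is Lipschitz.
- For some $c,\kappa\in(0,1)$, we have $d(W_{\mathbf i},W_{\mathbf j})\ge c\kappa^n$ whenever $\mathbf i$ and $\mathbf j$ differ within the first $n$ symbols.

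**(H5) Equilibrium states.** Let $\psi$ be Hölder continuous.

(a) An equilibrium state of $\psi$ exists [Ne].

(b) Two homoclinically related ergodic hyperbolic equilibrium states of $\psi$ coincide ([BCL, Corollary 1.2], [LMN, Corollary 1.2]; see also [BCLLY, Corollary 1.6]). So do two homoclinically related ergodic SRB measures [LOP, §4].

(c) An ergodic equilibrium state of positive entropy is Bernoulli or Bernoulli times a rotation. For a Reeb flow it is Bernoulli [LLS].

(d) If $\psi$ is a positive entropy potential and $\mu$ is an ergodic equilibrium state, then $\operatorname{supp}\mu$ contains $\operatorname{supp}\nu$ for every $\nu\sim\mu$ [LOP, Proposition 3.4].

## 4. Proofs of Theorems C and A

Assume that $\varphi$ has complete tubes, with exceptional set $E$. Interiors and boundaries of subsets of a transverse disc are taken within that disc.

### 4.1. Lifting paths

**Lemma 4.1.** *Let $D$ have a complete tube, and let $Q\subset\operatorname{int}D$ be compact. Let $c:[0,1]\to M\setminus E$ be a piecewise smooth path with $c(0)=\varphi^t(x)$, where $x\in\operatorname{int}Q$. Then for some $s_*\in(0,1]$, the path $c|_{[0,s_*]}$ has a lift $\tilde c$ to $Q\times\mathbb R$ starting at $(x,t)$, and either $s_*=1$ or $\tilde c(s_*)\in\partial Q\times\mathbb R$.*

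*For paths of uniformly bounded length, the minimum of the second coordinate of $\tilde c$ tends to $+\infty$ as $t\to+\infty$.*

*Proof.* The map $\Phi$ is a local isometry on $\operatorname{int}D\times\mathbb R$. A lift defined on a half-open interval has finite length, so it has a limit by completeness. It can be continued unless the path has ended or the limit lies in $\partial Q\times\mathbb R$.

Given $\ell$ and $N$, the closed $\ell$-neighbourhood of $D\times[-N,N]$ is compact. So it lies in some $D\times[-N',N']$. A lift of length at most $\ell$ that starts above height $N'$ therefore stays above height $N$. ∎

### 4.2. Quadrilaterals

**Lemma 4.2.** *Let $\mu$ be ergodic with positive entropy, let $O\sim\mu$ be periodic, and let $F\supset E$ be a finite union of periodic orbits. Then there are a disc $D$ with complete tube, a smooth coordinate square $R=[-1,1]^2\subset\operatorname{int}D\setminus F$, and smooth functions $\sigma_-<\sigma_+$ and $\chi_-<\chi_+$ from $[-1,1]$ to $(-1,1)$ such that:*

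- *the graphs $y=\sigma_\pm(x)$ are arcs of $W^s(O)$, and the graphs $x=\chi_\pm(y)$ are arcs of $W^u(O)$;*
- *the interior of*
$$Q=\{\sigma_-(x)\le y\le\sigma_+(x),\ \ \chi_-(y)\le x\le\chi_+(y)\}$$
*contains a point $p\in\operatorname{supp}\mu$.*

*Proof.* Choose a compact Pesin block $\Pi\subset\operatorname{supp}\mu\setminus F$ of positive measure, consisting of points that satisfy (H3). Take $p_0\in\operatorname{supp}(\mu|_\Pi)$ and a disc $D$ with complete tube that has $p_0$ in its interior. Let $\pi$ be the local projection to $D$ along the flow.

Choose coordinates on $D$ centred at $p_0$, with axes tangent to the stable and unstable directions. Rescale them so that $R$ is small and disjoint from $F$. By (H1), there is a compact neighbourhood $\Pi'$ of $p_0$ in $\Pi$ with the following property. For $q\in\Pi'$, the local stable and unstable manifolds of $q$ cut $R$ in graphs $y=\sigma_q(x)$ and $x=\chi_q(y)$, which pass through $\pi(q)$ and take values in $(-\frac12,\frac12)$. Two stable graphs are equal or disjoint, and the same holds for unstable graphs. Also $\mu(\Pi')>0$.

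The points of $\Pi'$ with a given stable graph lie in a compact piece of one stable manifold. On such a piece the family $\{\varphi^t\}_{t\ge0}$ is equicontinuous, so the local entropy vanishes at almost every point of it. Since $h_\mu(\varphi)>0$, the piece has measure zero by the Brin–Katok theorem [BK]. The same argument applies to unstable graphs.

Hence there is $q\in\Pi'$ for which neither $\sigma_q(0)$ nor $\chi_q(0)$ is maximal or minimal over $\Pi'$. The point $p=\pi(q)\in\operatorname{supp}\mu$ lies strictly between two stable graphs and strictly between two unstable graphs. By (H3), these four graphs can be approximated by graphs in $W^s(O)$ and $W^u(O)$ respectively. ∎

### 4.3. From crossing to transversality

The next lemma is a form of the dynamical Sard theorem [BCS, Theorem 4.2]. We include a direct proof.

**Lemma 4.3.** *Let $O$ be a hyperbolic periodic orbit with a transverse homoclinic orbit. Let $R=[-1,1]^2$ be a coordinate square in the interior of a transverse disc, and let the graph of $\sigma:[-1,1]\to(-1,1)$ be a smooth arc of $W^s(O)$. Let $\gamma:[0,1]\to R$ be a $C^\infty$ path whose endpoints lie strictly on opposite sides of this graph. Then for some $t$ we have $\gamma(t)\in W^s(O)$ and $\gamma'(t)\notin TW^s(O)$.*

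*Proof.* A flow holonomy maps a neighbourhood of the graph diffeomorphically into the transversal of (H4), and maps the graph into the interior of $W_{000\ldots}$. Pull back the arcs whose codes begin with a fixed long block of zeros, and delete this block from the codes.

This gives disjoint graphs $\sigma_{\mathbf i}$, $\mathbf i\in\{0,1\}^{\mathbb N}$, each of which separates the endpoints of $\gamma$. They depend continuously on $\mathbf i$ in the $C^\infty$ topology, and a dense set of them lies in $W^s(O)$. For some $C$ they satisfy, pointwise,
$$|\sigma_{\mathbf i}'-\sigma_{\mathbf j}'|\le C|\sigma_{\mathbf i}-\sigma_{\mathbf j}|, \tag{2}$$
$$|\sigma_{\mathbf i}-\sigma_{\mathbf j}|\ge C^{-1}\kappa^n\quad\text{if $\mathbf i,\mathbf j$ differ within the first $n$ symbols}. \tag{3}$$

Write $\gamma(t)=(x(t),y(t))$ and $F_{\mathbf i}(t)=y(t)-\sigma_{\mathbf i}(x(t))$. Choose a zero $t_{\mathbf i}\in(0,1)$ of each $F_{\mathbf i}$. These zeros are distinct because the graphs are disjoint. Let $Z$ be the set of all of them.

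Suppose that $F_{\mathbf i}'(t_{\mathbf i})=0$ for every $\mathbf i$. At $t_{\mathbf j}$ we then have $F_{\mathbf i}=F_{\mathbf i}-F_{\mathbf j}$ and $F'_{\mathbf i}=F'_{\mathbf i}-F'_{\mathbf j}$. So (2) gives $|F_{\mathbf i}'|\le C'|F_{\mathbf i}|$ on $Z$.

Near a zero of finite order, $|F_{\mathbf i}'/F_{\mathbf i}|$ tends to infinity. Thus $F_{\mathbf i}$ vanishes to infinite order at $t_{\mathbf i}$ whenever this point is not isolated in $Z$. That is the case for all but countably many $\mathbf i$. For these $\mathbf i$ and every $m$, Taylor's formula gives
$$|F_{\mathbf i}(t)|\le C_m|t-t_{\mathbf i}|^m,$$
with $C_m$ independent of $\mathbf i$.

Choose one such code in each of the $2^n$ cylinders of length $n$. Two of them satisfy $|t_{\mathbf i}-t_{\mathbf j}|\le2^{1-n}$. By (3),
$$C^{-1}\kappa^n\le|F_{\mathbf i}(t_{\mathbf j})|\le C_m2^{m(1-n)}.$$
This fails when $2^{-m}<\kappa$ and $n$ is large.

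So some $F_{\mathbf i}$ has a simple zero in $(0,1)$. A simple zero persists for nearby codes, and some of these have their graphs in $W^s(O)$. ∎

### 4.4. Proof of Theorem C(1)

Let $\mu_1,\mu_2$ be ergodic measures of positive entropy supported in $\omega(z)$. By (H2), choose distinct hyperbolic periodic orbits $O_i\sim\mu_i$ outside $E$, each with a transverse homoclinic orbit. By symmetry, it suffices to show that $W^u(O_1)$ meets $W^s(O_2)$ transversally.

Apply Lemma 4.2 to $\mu_i$ and $O_i$, with $F=E\cup O_1\cup O_2$. We obtain
$$p_i\in\operatorname{int}Q_i,\qquad Q_i\subset R_i\subset D_i.$$
Both $p_i$ lie in $\omega(z)$. So there are a point $x_1\in\operatorname{int}Q_1$ on the orbit of $z$ and times $t_n\to+\infty$ such that $y_n=\varphi^{t_n}(x_1)$ lies in $D_2$ and converges to $p_2$.

**Step 1: $W^u(O_1)$ meets $\operatorname{int}Q_2$.** Fix a smooth path from $p_2$ to a point $w$ on an unstable side of $Q_2$, lying in $\operatorname{int}Q_2$ except at $w$. Precede it by the short segment from $y_n$ to $p_2$. This gives paths $c_n$ of uniformly bounded length.

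By Lemma 4.1, lift $c_n$ to $Q_1\times\mathbb R$, starting at $(x_1,t_n)$. The lift stops at a parameter $s_n$ and a point $(q_n,\tau_n)$, where
$$\varphi^{\tau_n}(q_n)=c_n(s_n),\qquad\tau_n\to+\infty .$$

If $s_n=1$, then $\varphi^{-\tau_n}(w)\in Q_1$. This is impossible for large $n$, because $w\in W^u(O_2)$ and $O_2\cap Q_1=\emptyset$. So for large $n$ we have $q_n\in\partial Q_1$ and $\varphi^{\tau_n}(q_n)\in\operatorname{int}Q_2$.

The stable sides of $Q_1$ converge uniformly to $O_1$ under the forward flow, and $O_1\cap Q_2=\emptyset$. Hence $q_n$ lies on an unstable side for large $n$. This gives a point $q=\varphi^{\tau_n}(q_n)$ in $W^u(O_1)\cap\operatorname{int}Q_2$.

**Step 2: $W^u(O_1)$ crosses $W^s(O_2)$.** In $R_2$, consider the strip
$$\widehat Q=\{\chi_-(y)\le x\le\chi_+(y),\ |y|\le1\}.$$
Choose a $C^\infty$ path $c$ in $W^u(O_1)$ from $q$ to a point of $O_1$. It avoids $E$, because $O_1$ is the only periodic orbit in $W^u(O_1)$.

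Lift $c$ to $\widehat Q\times\mathbb R$, starting at $(q,0)$, and write the lift as $(\gamma(s),t(s))$. The lift cannot reach the end of $c$, because $O_1$ does not meet $\widehat Q$. So $\gamma$ ends on $\partial\widehat Q$.

The path $\gamma(s)=\varphi^{-t(s)}(c(s))$ is a $C^\infty$ path in $W^u(O_1)$. It cannot meet the two sides $x=\chi_\pm(y)$, since these lie in $W^u(O_2)$ and $O_1\neq O_2$. It therefore ends on $y=1$ or $y=-1$.

Since $\gamma$ starts strictly between the graphs of $\sigma_-$ and $\sigma_+$, one of these graphs separates its endpoints. By Lemma 4.3, at some point of $W^s(O_2)$ the vector $\gamma'\in TW^u(O_1)$ is not tangent to $W^s(O_2)$. The two surfaces are transverse at that point. ∎

### 4.5. The remaining assertions

The first assertion of C(2) follows from C(1) and (H5b).

For the second, note that the support of an ergodic measure is the limit set of a typical point. Suppose the intersection of the supports of two such states $\mu_1,\mu_2$ carries a measure of positive entropy. Then it carries an ergodic one, $\nu$. By C(1), $\mu_1\sim\nu\sim\mu_2$, so $\mu_1=\mu_2$ by (H5b).

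Now let $\varphi$ be transitive. By C(1), all ergodic measures of positive entropy are homoclinically related. Almost every ergodic component of an equilibrium state is an equilibrium state. By Ruelle's inequality, almost every ergodic component of an SRB measure is SRB, and so has positive entropy. Hence C(3) follows from (H5a)–(H5d).

Theorem A follows from B(1), C(3) and the Reeb case of (H5c). ∎

## 5. Proof of Theorem D

We hide hyperbolic sets inside plugs that do not change the return map of an ambient suspension flow.

**A half-plug.** Let $N$ be a complete hyperbolic surface of genus one with a single end, which is a funnel $\{r\ge0\}$ with metric $dr^2+\cosh^2\!r\,d\theta^2$. Let $N_j$ be the compact part bounded by $\{r=j\}$. Let $G$ be the geodesic vector field on $T^1N$.

The vectors whose geodesics are bounded form a hyperbolic basic set $\Lambda\subset T^1N_0$. It has entropy $h_\Lambda>0$ and a unique MME [Bo]. It is neither an attractor nor a repeller. So the vectors with a bounded forward or backward orbit form a set of Liouville measure zero [BR].

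Let $H$ be the set of unit vectors based in $N_2$ whose complete geodesic meets $N_1$. In the funnel, $r$ is convex along geodesics. Moreover $\cosh r\,\sin\vartheta$ is constant along them, where $\vartheta$ is the angle with $\partial_r$. It follows that $H$ is a compact manifold with corners, whose boundary has three parts:

- an entry annulus $S_-$ of inward vectors at $r=2$ with $|\sin\vartheta|\le\cosh1/\cosh2$;
- the corresponding exit annulus $S_+$ of outward vectors;
- a lateral part, made of orbit segments from $\partial S_-$ to $\partial S_+$.

Both annuli are transverse to $G$. The maximal invariant set in $H$ is $\Lambda\subset\operatorname{int}H$.

Multiplying a vector field by a positive function, and dividing its invariant volume by that function, leaves the flux form $i_G\mathrm{vol}$ unchanged. Make such a time change on $H$ so that orbits near the lateral boundary cross $H$ in time $1/4$.

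**The plug.** Let $\overline H$ be a copy of $H$ with the opposite vector field and the opposite volume form. Glue $H$ to $\overline H$ by the identity of $S_+$, using flow coordinates to define the smooth structure. The result $\mathcal P$ carries a smooth volume-preserving vector field without zeros.

An orbit that enters at $x\in S_-$ and reaches $S_+$ retraces its path in $\overline H$. So it leaves $\mathcal P$ at the copy of $x$. Almost every point of $S_-$, and almost every point of $\mathcal P$, lies on such an orbit. Flow coordinates identify a neighbourhood of $\partial\mathcal P$ with a neighbourhood of the boundary of $S_-\times[\frac14,\frac34]$, carrying the vertical unit field.

**Insertion.** Let $A\in SL_2(\mathbb Z)$ be hyperbolic, and consider its suspension flow with roof $1$. Choose $k$ disjoint closed annuli $S_1,\dots,S_k\subset\mathbb T^2$. After scaling the volume of $\mathcal P$, identify each $S_i$ with $S_-$ so that area corresponds to flux. Replace each $S_i\times[\frac14,\frac34]$ by a copy of $\mathcal P$.

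This gives a closed three-manifold with a $C^\infty$ volume-preserving vector field without zeros. It contains $2k$ disjoint copies of $\Lambda$.

Choose $c>1$ with $c\,h_\Lambda>2h_{\rm top}(A)$. Make a last time change, supported inside the plugs, after which the field equals $\pm cG$ on $k$ copies of $\Lambda$ and $\pm G$ on the other $k$.

**The volume.** The first return map to the torus $\mathcal T=\mathbb T^2\times\{0\}$ equals $A$ wherever it is defined. It is defined almost everywhere, and the return time is at least $1/2$. Almost every orbit meets $\mathcal T$.

So the flow with its invariant volume is a special flow over $(A,\operatorname{Leb})$ with integrable roof. It is therefore ergodic, and it has positive entropy by Abramov's formula. Since the volume has full support, the flow is transitive.

**The MMEs.** Let $\nu$ be an ergodic measure. If its typical orbits meet $\mathcal T$, Abramov's formula gives $h_\nu\le2h_{\rm top}(A)$.

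Otherwise, its typical orbits stay in one plug for all time. They cross $S_+$ at most once, so by recurrence $\nu$ is carried by one copy of $\Lambda$.

Hence the topological entropy is $c\,h_\Lambda$. The ergodic MMEs are exactly the unique MMEs of the $k$ accelerated copies of $\Lambda$, and none of them has full support. ∎
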